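\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\sm}{\setminus}
\newcommand{\se}{\subseteq}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Tcal}{\mathcal T}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\poly}{poly}

\newtheorem{thm_intro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\title[Nearly canonical tree-decompositions]{Nearly canonical tree-decompositions and isomorphism of graphs with an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tree-decomposition of a graph is \emph{canonical} if all automorphisms preserve it. Even at bounded tree-width, this can force a part with exponentially many symmetries.

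We show that every connected $n$-vertex graph with no $K_h$ minor has a tree-decomposition such that the automorphisms have at most $2^{\poly(h)}n^7$ restrictions to each part. The construction yields an isomorphism test for $K_h$-minor-free graphs that runs in time $2^{\poly(h)}n^{O(1)}$. The fixed-parameter algorithm of Lokshtanov, Pilipczuk, Pilipczuk and Saurabh comes with no computable bound on its dependence on $h$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\emph{Canonical} tree-decompositions of a graph are those that are invariant under its automorphisms. Robertson and Seymour~\cite{GM10} showed that one tree-decomposition can tell all tangles of a given order apart. Carmesin, Diestel, Hamann and Hundertmark~\cite{CDHH} achieved this canonically, and Carmesin and Gollin~\cite{CG} showed that the separable $k$-blocks can be made parts at the same time.

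A main reason to ask for canonicity is the isomorphism problem, since canonically decomposed graphs can be compared part by part. This helps only if the parts are easy to compare. But cyclic structures, as studied in~\cite{BCKP,KP}, can force large parts with many symmetries.

The natural test case is the class of graphs with no $K_h$ minor. For fixed $h$, polynomial-time isomorphism tests are due to Ponomarenko~\cite{Pon} and Grohe~\cite{Grohe}. Grohe, Neuen and Wiebking~\cite{GNW} obtained time $n^{(\log h)^{O(1)}}$. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS} obtained time $f(h)n^{O(1)}$ by means of canonical decompositions, with a function $f$ that is not shown to be computable. A single-exponential dependence on the parameter was known for tree-width~\cite{GNSW,LPPStw}, and for graphs with no $K_{3,h}$ minor, which include those of bounded genus~\cite{Neuen}. We obtain it for every excluded minor.

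\begin{thm_intro}\label{intro:iso}
There is a deterministic algorithm that, given $h$ and two $n$-vertex graphs with no $K_h$ minor, decides in time $2^{\poly(h)}n^{O(1)}$ whether they are isomorphic.
\end{thm_intro}

The exponent of $n$ is an absolute constant, and the algorithm uses no group theory. It rests on an algorithmic version of the following result.

\begin{thm_intro}\label{intro:td}
Every connected $n$-vertex graph $G$ with no $K_h$ minor has a tree-decomposition such that the automorphisms of $G$ have at most $2^{\poly(h)}n^7$ distinct restrictions to each part.
\end{thm_intro}

Example~\ref{ex:canonical} shows that this tree-decomposition cannot be chosen canonically. Our methods do, however, describe the parts of the canonical decompositions of~\cite{CG}; see Corollary~\ref{cor:canonical}. The polynomials above have very large degree, inherited from~\cite{GSW}. Unlike~\cite{LPPS}, we do not compute canonical labellings.

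The aim of splitting a highly connected part into a rigid piece and a piece of bounded tree-width is taken from~\cite{LPPS}. Individualising vertices in small colour classes, and lifting trees along colour classes, are ideas from~\cite{GNW}. We add two ingredients. First, after two free choices, a small minimal separator can be identified by choices from small classes alone (Lemma~\ref{lem:pin}). Second, one suitable small separator makes a whole highly connected part rigid, up to bounded tree-width (Theorem~\ref{thm:walls} and Lemma~\ref{lem:seed}).

Section~\ref{sec:prelims} collects definitions and the results we quote. Section~\ref{sec:methods} contains our tools, and Section~\ref{sec:proof} combines them.

\section{Preliminaries}\label{sec:prelims}

Graphs are finite and simple, and undefined terms follow~\cite{Diestel}. Throughout, $G$ has $n$ vertices, and $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$. We assume $h\ge5$. An algorithm is \emph{fast} if it is deterministic and runs in time $2^{\poly(h)}n^{O(1)}$.

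\subsection{Tree-decompositions}

A component $D$ of $G-S$ is \emph{full} if $N(D)=S$. A set with two full components is a \emph{minimal separator}. A non-empty set $\Omega$ is a \emph{potential maximal clique} if it has no full component and any two of its vertices are joined by a path with no inner vertex in $\Omega$.

The next theorem is obtained by turning the given parts into cliques, passing to a minimal triangulation inside the resulting graph, and taking a clique tree.

\begin{theorem}[\cite{BT,PS,RTL}]\label{thm:pmc}
From a tree-decomposition of a non-empty graph $H$ one can compute in polynomial time a tree-decomposition with at most $|V(H)|$ nodes in which every part is a potential maximal clique contained in one of the given parts, and every non-empty adhesion set is a minimal separator.
\end{theorem}

\begin{theorem}[Cygan et al.~\cite{Cygan}]\label{thm:unbreakable}
Given a connected graph $G$ and $k\ge1$, one can compute in time $2^{O(k\log k)}n^{O(1)}$ a tree-decomposition of adhesion at most $k$ with the following property. For every part $P$ and every separation $(A,B)$ of order at most $k$, one of $A\sm B$ and $B\sm A$ contains at most $(k+1)^5$ vertices of $P$.
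\end{theorem}

\begin{theorem}[Gorsky, Stamoulis, Thilikos and Wiederrecht~\cite{GSTW}]\label{thm:grid}
There is a fast algorithm that, given $g\ge1$ and a graph with no $K_h$ minor, finds a $g\times g$ grid minor or a tree-decomposition with parts of size at most $\poly(h)\cdot g$.
\end{theorem}

\subsection{Equitable partitions}

A partition of $V(G)$ into \emph{classes} is \emph{equitable} if, for any two classes $C$ and $C'$, possibly equal, all vertices of $C$ have the same number of neighbours in $C'$. A vertex that forms a class by itself is a \emph{singleton}. A partition stays equitable if we delete a class, or an edge between two singletons.

For $X\se V(G)$ let $\pi(X)$ be the coarsest equitable partition in which the vertices of $X$ are singletons. Colour refinement computes it in polynomial time. The \emph{closure} $\cl(X)$ is the set of all singletons of $\pi(X)$. It is monotone in $X$, and $\cl(\cl(X))=\cl(X)$.

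The \emph{quotient} has the classes as vertices, two distinct classes being adjacent if some edge of $G$ joins them. A \emph{lift} of a tree $\Gamma$ in the quotient is a copy of $\Gamma$ in $G$ that takes one vertex from each class of $\Gamma$, with adjacent classes giving adjacent vertices.

\begin{lemma}\label{lem:equitable}
Fix an equitable partition of $G$.
\begin{enumerate}
\item[(i)] Every tree in the quotient has a random lift whose vertex in each class is uniformly distributed in that class.
\item[(ii)] If $S$ is a union of classes and a component $D$ of $G-S$ contains a singleton, then $D$ is a union of classes.
\item[(iii)] If $D$ is a union of classes and $N(D)$ consists of singletons, then splitting all classes outside $D$ into singletons gives an equitable partition.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose a uniformly random vertex in one class and extend along the tree by uniformly random neighbours. The edges between two classes form a biregular graph, so each new vertex is uniformly distributed.

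For (ii), let $z\in D$ be a singleton and let $C$ be a class meeting $D$. The classes meeting $D$ contain a path from $C$ to $\{z\}$ in the quotient. By (i), every vertex of $C$ lies on a lift of this path. The lift avoids $S$, so $C\se D$.

For (iii), note that each vertex outside $D$ is adjacent to all or none of the vertices of any class in $D$.
\end{proof}

\begin{corollary}\label{cor:local}
Let $D$ be a component of $G-S$, let $z\in D$, and let $Y$ be disjoint from $D$. Then $\cl(Y)\cap D\se\cl(S\cup\{z\})$.
\end{corollary}

\begin{proof}
Split the classes of $\pi(S\cup\{z\})$ outside $D$ into singletons. By Lemma~\ref{lem:equitable}\,(ii) and (iii) the result is equitable, so it refines $\pi(Y)$. Its classes inside $D$ are classes of $\pi(S\cup\{z\})$.
\end{proof}

\subsection{Walls and renditions}

An \emph{$r$-wall} is a subdivided $r\times r$ hexagonal grid. It has maximum degree three, $r$ disjoint \emph{rows} and $r$ disjoint \emph{columns}, and every row meets every column. A $2r\times2r$ grid minor yields an $r$-wall as a subgraph. The rows and columns of a subwall are subpaths of rows and columns of the wall.

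A \emph{rendition} of $G$ in a closed connected surface consists of finitely many closed discs, the \emph{cells}, and a subgraph $G_c$ for each cell $c$. Some vertices of $G$, the \emph{nodes}, are placed at distinct points on the boundaries of cells. We require that two cells meet only in nodes, that the nodes in $G_c$ are exactly those on the boundary of $c$, and that the graphs $G_c$ are edge-disjoint, share only nodes, and have union $G$. The other vertices of $G_c$ are the \emph{inner} vertices of $c$.

A cell $c$ with at least four nodes is a \emph{vortex}, and the vertices of $G_c$ are then \emph{vortex vertices}. It has \emph{depth} at most $p$ if, whenever its nodes are split into two cyclic intervals, $G_c$ contains at most $p$ disjoint paths between them. A rendition is \emph{$p$-bounded} if the surface has Euler genus at most $p$ and there are at most $p$ vortices, each of depth at most $p$.

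We use the local structure theorem of Robertson and Seymour~\cite{GM16} with polynomial bounds. It provides a subwall that is flat in the rendition. We record only the consequence of flatness that we need.

\begin{theorem}[{Gorsky, Seweryn and Wiederrecht~\cite[Theorem~15.1]{GSW}; see also~\cite[Proposition~2.5]{PTW}}]\label{thm:local}
There are polynomials $p(h)$ and $r_0(h,k)$ with the following property. Let $G$ have no $K_h$ minor, and let $W$ be an $r$-wall in $G$ with $r\ge r_0(h,k)$. Then there are a set $A$ of at most $p(h)$ vertices, a $p(h)$-bounded rendition of $G-A$, and a $k$-subwall of $W$ avoiding $A$, each of whose rows contains a node and no vortex vertex.
\end{theorem}

\section{Construction methods}\label{sec:methods}

\subsection{Pinning small sets}

A sequence $v_1,\dots,v_j$ of vertices \emph{pins} every subset of $\cl(\{v_1,\dots,v_j\})$. Its \emph{cost} is the product, over all $i$, of the size of the class of $v_i$ in $\pi(\{v_1,\dots,v_{i-1}\})$. When we say that a set is pinned at cost $C$, we mean that a pinning sequence of cost at most $C$ has been computed.

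A sequence that pins $X$ also pins $\cl(X)$. Concatenating two sequences pins the union of their sets, at no more than the product of their costs.

\begin{lemma}\label{lem:list}
Let $X\se V(G)$ be pinned at cost $C$, and let $G'$ be a graph on $n$ vertices. In time $C\cdot n^{O(1)}$ one can list at most $C$ maps $X\to V(G')$ that include the restrictions of all isomorphisms $G\to G'$.
\end{lemma}

\begin{proof}
We guess the images $v_1',v_2',\dots$ of the vertices of the sequence in turn. Given $v_1',\dots,v_{i-1}'$, run colour refinement on the disjoint union of $G$ and $G'$, where each pair $v_j,v_j'$ with $j<i$ starts with a colour of its own. On $G$ this gives $\pi(\{v_1,\dots,v_{i-1}\})$. An isomorphism that agrees with our guesses preserves the resulting colours. So we may discard the branch unless every colour is equally frequent in both graphs, and we need only try vertices $v_i'$ of the colour of $v_i$. After the last guess, the colours determine the image of $X$.
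\end{proof}

\begin{lemma}\label{lem:pin}
Let $Y$ be pinned at cost $C$, and let $H=G-\cl(Y)$. Let $\Omega$ be a minimal separator or a potential maximal clique of $H$, with $|\Omega|\le w$. Then $Y\cup\Omega$ can be pinned at cost $Cn^2w^w$ in polynomial time. If $\Omega$ is a minimal separator, then any one prescribed vertex of a full component can be pinned along with it.
\end{lemma}

\begin{proof}
Neighbourhoods are taken in $H$. If $\Omega$ is a minimal separator, choose $u$ and $v$ in two distinct full components, with $u$ as prescribed. Otherwise choose a component $D$ of $H-\Omega$ with $|N(D)|$ maximum, and choose $u\in D$ and $v\in\Omega\sm N(D)$. If there is no component, skip this choice.

Append $u$ and $v$ to the sequence for $Y$. Then, as long as some vertex of $\Omega$ lies in a class of size between $2$ and $w$, append it. The cost is at most $Cn^2w^w$. In the final partition let $\Omega_1$ be the set of singletons in $\Omega$. The other vertices of $\Omega$ lie in classes of size greater than $w$. Suppose that there is such a vertex $s$. Its class lies in $H$, so $H-\Omega$ is non-empty, and $u$ and $v$ were chosen.

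We claim that for every connected subgraph $R$ of $H-\Omega_1$ there is a connected subgraph $R'$ of $H-\Omega$ that meets the same classes. Indeed, take a spanning tree on these classes in the quotient. Its lifts lie in $H-\Omega_1$, and a random lift meets $\Omega\sm\Omega_1$ with probability at most $w/(w+1)$. Note that $R'$ contains every singleton in $R$, and is adjacent to every singleton adjacent to $R$.

If $\Omega$ is a minimal separator, let $R$ consist of $s$ and the two full components. Then $R'$ joins $u$ to $v$ in $H-\Omega$, a contradiction.

Otherwise let $R$ be the component of $H-(\Omega\sm\{s\})$ containing $s$. It is adjacent to all other vertices of $\Omega$. Hence the component $D'$ of $H-\Omega$ containing $R'$ satisfies $N(D')\supseteq\Omega_1$. If $s\in N(D)$, then $u\in R$. This gives $D'=D$ and $v\in N(D)$, which is false. As $s$ was an arbitrary vertex of $\Omega\sm\Omega_1$, we conclude that $N(D)\se\Omega_1$. But then $N(D')\supseteq N(D)\cup\{v\}$, contrary to the choice of $D$.
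\end{proof}

\subsection{Obtaining isomorphism tests from pinned parts}

The following dynamic programme is of a standard kind; compare~\cite{Bod,OS}. It needs a decomposition of only one of the two graphs.

\begin{lemma}\label{lem:dp}
Let $G$ and $G'$ be connected graphs on $n$ vertices. Given a tree-decomposition of $G$ with $n^{O(1)}$ parts, each pinned at cost $C$, one can decide in time $(Cn)^{O(1)}$ whether $G\cong G'$.
\end{lemma}

\begin{proof}
Root the tree. For a connected set $R$ let $t(R)$ be the node closest to the root whose part meets $R$. We call $V(G)$ a \emph{region}. If $R$ is a region, then the components of $G[R\sm P_{t(R)}]$ are regions too, the \emph{children} of $R$. There are at most $n$ regions, and by induction $N(R)\se P_{t(R)}$ for each of them. Put $B_R=P_{t(R)}\cap(R\cup N(R))$, and compute a list of maps on $B_R$ by Lemma~\ref{lem:list}.

Consider the triples $(R,f,R')$ in which $f$ is an injective map on this list and $R'$ is a full component of $G'-f(N(R))$. Such a triple is \emph{good} if
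\begin{itemize}
\item $f$ is an isomorphism $G[B_R]\to G'[f(B_R)]$ with $f(B_R\cap R)\se R'$; and
\item there is a bijection $R_1\mapsto R_1'$ from the children of $R$ to the components of $G'[R'\sm f(B_R)]$ such that for each $R_1$ there is a good triple $(R_1,f_1,R_1')$ with $f_1=f$ on $N(R_1)$.
\end{itemize}
We find all good triples, children first, using bipartite matching.

By induction, the map $f$ of a good triple extends to an isomorphism from $G[R\cup N(R)]$ to $G'[R'\cup N(R')]$: combine $f$ with the extensions of the maps $f_1$. Conversely, every isomorphism $\psi\colon G\to G'$ makes all the triples $(R,\psi|_{B_R},\psi(R))$ good. So $G\cong G'$ if and only if there is a good triple with $R=V(G)$.
\end{proof}

\subsection{Finding strips in linkages}

A \emph{linkage} is a set of disjoint paths, each with a designated start and end. A \emph{strip} of a linkage $\Pcal$ in a graph $H$ is a sequence of distinct paths $P_1,\dots,P_7\in\Pcal$, with $P_i$ running from $x_i$ to $y_i$, such that the following hold.
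\begin{enumerate}
\item[(S1)] For $2\le i\le6$, if a path in $H$ with no inner vertex on $\Pcal$ joins $P_i$ to another path $P\in\Pcal$, then $P\in\{P_{i-1},P_{i+1}\}$.
\item[(S2)] For $2\le i\le5$, the graph $H-P_{i-1}-P_{i+2}$ does not contain an $x_i$--$y_{i+1}$ path and an $x_{i+1}$--$y_i$ path that are disjoint.
\end{enumerate}
A strip remains a strip in every subgraph of $H$ that contains $\Pcal$.

\begin{lemma}\label{lem:strip}
Let $H$ have a $p$-bounded rendition, where $p\ge1$. Let $B$ be a path in $H$ that contains a node and no vortex vertex. Let $F\se N(B)$ have even size and contain at most one inner vertex of each cell. Then $F$ can be split into halves $F_1,F_2$ such that every linkage of $44p^3$ paths from $F_1$ to $F_2$ in $H-B$ has a strip in $H-B$.
\end{lemma}

\begin{proof}
We begin with a consequence of Euler's formula.
\begin{enumerate}
\item[$(*)$] Consider at least $4pj$ internally disjoint arcs between two points of the surface, and at most $p$ connected sets, the \emph{obstacles}, that avoid the arcs. Then there are $j$ consecutive arcs such that the $j-1$ faces between them are discs, each bounded by two of the arcs and free of obstacles.
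\end{enumerate}
Indeed, the sum of $\lambda/2-\chi$ over all faces equals the Euler genus, where $\lambda$ is the boundary length of the face and $\chi$ its Euler characteristic. A face that is not a disc of length two contributes at least $\lambda/4$. So these faces have total length at most $4p$, and they occupy at most $2p$ angles at the first point. At most $p$ further angles belong to faces containing obstacles. Among the remaining angles, some $j-1$ are consecutive. This proves $(*)$.

Let $U$ consist of $F$, the nodes and the vortex vertices. For each cell $c$ that is not a vortex, join two vertices of $U\cap V(G_c)$ if the subgraph $G_c$ of the cell contains a path between them with no inner vertex in $U$. These edges can be drawn inside $c$, since they involve at most three nodes and one other vertex. Together with the subgraphs of the vortices, which we do not draw, they form a multigraph $T$ on $U$. Every connected subgraph of $H$ meets $U$ in a set that is connected in $T$.

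The nodes of $B$ are connected by drawn edges, and each vertex of $F$ is joined to one of them by a drawn edge. Contract the nodes of $B$ to a point. Keep one edge from this point to each vertex of $F$, and delete its other edges. Now split the point into two vertices $a$ and $b$, each receiving half of these edges, consecutive in the rotation. Let $F_1=N(a)$ and $F_2=N(b)$. A linkage as in the statement becomes a set of $44p^3$ internally disjoint $a$--$b$ paths.

We claim that fewer than $4p^2(p+3)$ of these paths contain a vortex vertex. Otherwise $4p(p+3)$ of them have their first vortex vertex on the same vortex $c$. Extend their initial segments by radii of $c$ to its centre. Apply $(*)$ with $j=p+3$, the obstacles being $b$ and the interiors of the other vortices. The resulting faces and arcs form a closed disc $\Delta$ that does not contain $b$, and the nodes of $c$ in $\Delta$ form an interval. Each of the $p+1$ paths with an inner arc must leave $\Delta$ without meeting the two outer paths. It can do so only along a path through $c$ from this interval to its complement. This contradicts the depth of $c$.

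So at least $28p$ paths contain no vortex vertex, and these are arcs. Apply $(*)$ with $j=7$, the obstacles being the interiors of the vortices. We obtain paths $P_1,\dots,P_7$ spanning a closed disc with no vortex vertex. No other path of the linkage has a vertex inside this disc: it would be trapped in one of the six faces, and hence would be one of the arcs.

A connected subgraph of $H-B$ that contains $P_i$ and avoids $P_{i-1}$ and $P_{i+1}$ has all its vertices from $U$ in the disc between these two paths. This gives (S1). Two paths as in (S2) would give internally disjoint $a$--$b$ arcs in the disc between $P_{i-1}$ and $P_{i+2}$ whose orders at $a$ and at $b$ disagree. This is impossible by the Jordan curve theorem.
\end{proof}

\subsection{Exchanging paths along classes}

Our next lemma says that non-singleton classes destroy strips. The exceptional set $\Lambda$ will consist of apex vertices. Averaging a flow over classes, as in the first step, is an instance of the averaging of linear programmes in~\cite{GKMS}.

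\begin{lemma}\label{lem:exchange}
Let $H$ be a graph with an equitable partition, and let $\ell\ge2$ and $p\ge1$. Let $\ell$ \emph{sources} and $\ell$ \emph{sinks} be given, all distinct singletons, and suppose that some linkage of $\ell$ paths joins the sources to the sinks. Let $Z$ be a union of non-singleton classes that is connected in the quotient and meets every path from a source to a sink. Let $\Lambda$ be a set of at most $p$ vertices, each in a class of size greater than $\sigma=3\ell^2p$.

Then $H-\Lambda$ contains a linkage of $\ell$ paths from the sources to the sinks that has no strip in $H-\Lambda$.
\end{lemma}

\begin{proof}
\textbf{Step 1: choosing the linkage.}
Consider the non-negative flows on ordered pairs of adjacent classes in which each source supplies one unit, each sink absorbs one unit, and each class $C$ has load at most $|C|$. The \emph{load} is the larger of inflow and outflow. These flows form a polytope. Every linkage \emph{projects} to a point of it, by counting its edges between classes.

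Let $\varphi$ be a vertex of the polytope with minimum total flow. Its support has no directed cycle. So all loads are at most $\ell$, and we can order the classes linearly so that $\varphi$ only runs forwards.

Spread each value $\varphi(C,C')$ evenly over the edges from $C$ to $C'$. As the partition is equitable, this gives a flow in $H$ that divides the load of each class evenly among its vertices. It therefore respects unit vertex capacities. By flow integrality it is the expectation of a random linkage $\Pcal$ whose edges run forwards. As $\varphi$ is a vertex of the polytope, every outcome projects to $\varphi$. Thus each path of $\Pcal$ meets classes in increasing order, and the number of paths meeting a class is its load. A vertex of a class $C$ lies on $\Pcal$ with probability at most $\ell/|C|$.

Call a class \emph{shared} if its load is at least two. Fix one outcome, and let $\Gamma_x$ be the sequence of classes of its path from the source $x$. In every outcome, the path from $x$ follows $\Gamma_x$ up to and including its first shared class, and to the end if there is none. We define one or two \emph{test paths} in the quotient for each $x$.
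\begin{itemize}
\item Suppose that $\Gamma_x$ has a shared class, and let $C_x$ be the first. The first test path is $\Gamma_x$ up to $C_x$. For the second, choose a source $x'\ne x$ with $C_x\in\Gamma_{x'}$, and take $\Gamma_{x'}$ up to $C_x$.
\item Otherwise let $M_x$ be a shortest path of classes in $Z$ from $\Gamma_x$ to a class of positive load outside $\Gamma_x$. It exists by our assumptions on $Z$, and its inner classes have load zero. The test path follows $\Gamma_x$ to the start of $M_x$, and then $M_x$.
\end{itemize}

A vertex in the last class of a test path is \emph{blocked} if every lift ending at it meets $\Lambda$. By Lemma~\ref{lem:equitable}\,(i), each test path blocks at most a fraction $p/\sigma$ of its last class. The expected number of vertices on $\Pcal$ that are blocked or lie in $\Lambda$ is thus at most $(2\ell+1)\ell p/\sigma<1$. Fix an outcome $\Pcal$ with no such vertex, and suppose that $P_1,\dots,P_7$ is a strip of it in $H-\Lambda$.

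\textbf{Step 2: the paths $P_3,P_4,P_5$ meet no shared class.}
Suppose otherwise, and choose $i\in\{3,4,5\}$ so that $C=C_{x_i}$ is defined and as early as possible. Let $v$ be the vertex of $P_i$ in $C$, and let $L$ be the union of the classes of $\Gamma_{x_i}$ before $C$. No other path of $\Pcal$ meets $L$.

Let $P$ be any other path of $\Pcal$ that meets $C$, say in $v'$. The first test path of $x_i$ has a lift $R$ from $x_i$ to $v'$ that avoids $\Lambda$. Since $R-v'$ lies in $L$, (S1) gives $P\in\{P_{i-1},P_{i+1}\}$.

An \emph{approach} is a path in $H-\Lambda$ from a vertex $z$ on $\Pcal$ to $v$, with no inner vertex on $\Pcal$, whose vertices other than $v$ lie outside $L$ and in classes before $C$. No approach starts on $P$. Indeed, we could then follow $R$ to $v'$ and continue along $P$. We could also follow $P$ to $z$, take the approach, and continue from $v$ along $P_i$. These two paths are disjoint and avoid all other paths of $\Pcal$, contradicting (S2).

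It follows that $P$ meets a shared class before $C$. Otherwise its own first test path would end in $C$, and a lift of it ending at $v$ and avoiding $\Lambda$ would contain an approach from $P$.

Now take a lift of the second test path of $x_i$ that ends at $v$ and avoids $\Lambda$. It starts at the source $x_i'$ and avoids $L$, so it contains an approach. This starts at a vertex $z$ on some $P'\ne P_i$. By (S1) we have $P'\in\{P_{i-1},P_{i+1}\}$, and by the above $P'$ does not meet $C$. In particular $P'\ne P$.

The path $P'$ also meets a shared class before $C$. For if not, then the class of $z$ is not shared. It lies on $\Gamma_{x_i'}$ and on the sequence $\Gamma_x$ of the source $x$ of $P'$, so $x=x_i'$. Then $C$ is the first shared class of $\Gamma_x$, and $P'$ meets $C$ after all.

So both $P_{i-1}$ and $P_{i+1}$ meet shared classes before $C$. One of $i-1$ and $i+1$ lies in $\{3,4,5\}$, contrary to the choice of $i$.

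\textbf{Step 3: an exchange.}
By Step 2, the path $M=M_{x_4}$ is defined. Its last class contains a vertex of another path of $\Pcal$, and this vertex is not blocked. By (S1), that path is $P_j$ with $j\in\{3,5\}$. By Step 2 again, $\Gamma=\Gamma_{x_4}\cup M\cup\Gamma_{x_j}$ is a tree in the quotient whose classes meet no path of $\Pcal$ other than $P_4$ and $P_j$.

Take all lifts of $\Gamma$ that avoid $\Lambda$, and let $J$ be the union of their subpaths over $M$, directed along $M$. Every class of $M$ has at least two vertices. So for any vertex $u$ of $J$, a random lift of $\Gamma$ avoids $\Lambda\cup\{u\}$ with probability at least $1/2-p/\sigma>0$. By Menger's theorem, $J$ contains two disjoint lifts $M'$ and $M''$ of $M$.

Each end of $M'$ and $M''$ lies on a lift of $\Gamma_{x_4}$ or $\Gamma_{x_j}$ that avoids $\Lambda$. Along these lifts, extend $M'$ to an $x_4$--$y_j$ path and $M''$ to an $x_j$--$y_4$ path. Outside $M$ the two paths use different classes, so they are disjoint. This contradicts (S2).
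\end{proof}

\section{Proof of the main result}\label{sec:proof}

From now on, $G$ is connected and has no $K_h$ minor. With $p=p(h)\ge1$ and $r_0$ from Theorem~\ref{thm:local}, put
\[
\ell=44p^3,\quad \sigma=3\ell^2p,\quad k=12\ell+2p\sigma,\quad r=\max\{r_0(h,k),\,2(k+1)^5+2\}.
\]
Two $r$-walls are \emph{linked} if, for every set $S$ of fewer than $k$ vertices, all their rows that avoid $S$ lie in one component of $G-S$.

\begin{theorem}\label{thm:walls}
Fix an equitable partition of $G$, and let $D$ be a union of classes such that $N(D)$ consists of singletons. Let $W\se G[D]$ and $W^*\se G-D$ be linked $r$-walls. Then $W^*$ contains a singleton.
\end{theorem}

\begin{proof}
Suppose not. By Lemma~\ref{lem:equitable}\,(iii), applied to the complement of $D\cup N(D)$, we may assume that all vertices of $D$ are singletons.

Apply Theorem~\ref{thm:local} to $W$. Let $A$ and the rendition be as given there, and let $W'$ be the subwall. Every row of $W'$ meets $k$ columns of $W$. Hence, if such a row avoids a set $S$ with $|S|<k$, it lies in the same component of $G-S$ as the rows of $W^*$ that avoid $S$.

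It follows that every row of $W^*$ avoiding $A$ contains a node or a vortex vertex. Otherwise it consists of inner vertices of one cell with at most three nodes. Let $S$ consist of $A$ and these nodes. Some row of $W'$ avoids $S$, so it too consists of inner vertices of that cell. But it contains a node.

Let $A_1$ be the union of the classes of size at most $\sigma$ that meet $A$, and let $A^+=A\cup A_1$. Then $|A^+|\le2p\sigma$. The rows of $W^*$ avoiding $A^+$ lie in one component $K$ of $W^*-A^+$. Delete from the quotient all singleton classes and all classes in $A_1$, and let $Z$ be the union of the classes in the component that contains those of $K$. Put $\Lambda=A\cap Z$. The vertices of $\Lambda$ lie in classes of size greater than $\sigma$.

Let $B$ be a row of $W'$. It avoids $A^+$, and $B\cup N(B)$ avoids $Z$, since it consists of singletons. From each row of $W^*$ avoiding $A^+$ choose a node or a vortex vertex, and let $Y$ be the set of chosen vertices. By the second paragraph, no set of fewer than $12\ell$ vertices separates $N(B)$ from $Y$ in $G-A^+-B$. So this graph contains $12\ell$ disjoint $N(B)$--$Y$ paths.

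None of these paths starts at an inner vertex of a vortex. A path that starts at an inner vertex of another cell contains a node of that cell. We can therefore keep $4\ell$ of the paths so that their set $F$ of starts contains at most one inner vertex of each cell. Split $F$ into $F_1$ and $F_2$ by applying Lemma~\ref{lem:strip} to $G-A$ and $B$.

For each of the $2\ell$ paths from $F_1$, take its initial segment up to, but excluding, its first vertex in $Z$. Let $I$ be the union of these segments. Obtain $H$ from $G-A_1-(A\sm Z)-B$ by deleting every edge that has an end in $I$, has no end in $Z$, and is not an edge of $I$. Then every path from $F_1$ to $F_2$ in $H$ meets $Z$.

All neighbours of $Z$ in $G-A_1$ are singletons. So by Lemma~\ref{lem:equitable}\,(iii), the classes in $Z$ together with singletons for all other vertices form an equitable partition of $H$. Moreover, $H$ contains $K$ and our $4\ell$ paths.

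Let $S\se V(H)$ with $|S|<\ell$. For $i=1,2$, some path from $F_i$ avoids $S$ and ends on a row of $W^*$ that avoids $S$. These two rows are joined by a column avoiding $S\cup A^+$. So $S$ does not separate $F_1$ from $F_2$, and $H$ contains a linkage of $\ell$ paths from $F_1$ to $F_2$.

By Lemma~\ref{lem:exchange}, there is such a linkage in $H-\Lambda$ with no strip in $H-\Lambda$. But $H-\Lambda\se G-A-B$, so this contradicts Lemma~\ref{lem:strip}.
\end{proof}

Let $P\se V(G)$. An $r$-wall is \emph{rich} if each of its rows contains at least $\lfloor r/2\rfloor$ vertices of $P$. We call $P$ \emph{cohesive} if any two rich walls are linked and every component of $G-P$ has at most $k$ neighbours.

Fix a cohesive set $P$, and let $H$ be an induced subgraph of $G$. Its \emph{torso} $\widetilde H$ is the graph on $P\cap V(H)$ in which two vertices are adjacent if $H$ contains a path between them with no inner vertex in $P$. Let $\widehat H$ be obtained from $H$ by contracting each component of $H-P$ to a vertex. The neighbours of such a vertex form a clique in $\widetilde H$, so
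\begin{equation}\label{eq:tw}
\tw(\widehat H)\le\tw(\widetilde H)+1.
\end{equation}

\begin{lemma}\label{lem:dichotomy}
There are $c=\poly(h)$ and a fast algorithm that, given $H$ and $g\ge2r$, finds either a tree-decomposition of $\widetilde H$ with parts of size at most $cg$, or a $g\times g$ grid minor of $\widehat H$ together with a rich wall in $H$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:grid} to $\widehat H$, which is a minor of $G$. If we get a tree-decomposition, replace each contracted vertex in each part by its at most $k$ neighbours. If we get a grid minor, take an $r$-wall in $\widehat H$. Contracted vertices are pairwise non-adjacent, so every row has at least $\lfloor r/2\rfloor$ vertices in $P$. Replacing each contracted vertex by a path or a subdivided claw through its component gives a rich wall in $H$.
\end{proof}

We next look for a small separator with a rich wall on each side. The search adapts the recursive divisions of~\cite{FLS,Fred}.

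\begin{lemma}\label{lem:seed}
There is $w=\poly(h)$ with the following property. Given a cohesive set $P$, a fast algorithm finds a set $X\se P$ with $|X|\le w$, pinned at cost $2^{\poly(h)}n^2$. For every $Y\supseteq X$, a fast algorithm then finds a tree-decomposition of the torso of $G-\cl(Y)$ with parts of size at most $w$.
\end{lemma}

\begin{proof}
Put $b=2cr$, $d=3c(b+1)$ and $m=196d^2$. Let $T=\widetilde G$. For $L\se P$ let $H_L=G-(P\sm L)$, whose torso is $T[L]$. We write $\partial L$ for the neighbourhood of $L$ in $T$. We maintain a set $M\se P$ with $\tw(T-M)<b$, starting with $M=P$.

Suppose that $|M|>m$. We first show how to find $L\se P$ with
\begin{equation}\label{eq:window}
|\partial L|<|M\cap L|\le m.
\end{equation}
Write $\mu=|M\cap L|$. Starting with $L=P$, we shrink $L$ while keeping $|\partial L|\le7d\sqrt\mu$.

Let $\mu>m$, so that $|\partial L|\le\mu$. Deleting at most $2\mu$ vertices from $T[L\cup\partial L]$ leaves tree-width less than $b$. By~\eqref{eq:tw}, deleting the same vertices from $\widehat H_{L\cup\partial L}$ leaves tree-width at most $b$. So the latter graph has no grid minor of side $(b+1)(\lfloor\sqrt{2\mu}\rfloor+1)$, as such a grid contains more than $2\mu$ disjoint grids of side $b+1$. Lemma~\ref{lem:dichotomy} therefore gives a tree-decomposition of $T[L\cup\partial L]$ with parts of size at most $d\sqrt\mu$.

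For a suitable part $S$, the components of $T[L\cup\partial L]-S$ can be put into two groups, each containing at most $2\mu/3$ vertices of $M\cap L$. Let $L_1$ and $L_2$ be the intersections of these groups with $L$, and let $\mu_i=|M\cap L_i|$. Since $|S|\le\mu/12$, we have $\mu_1,\mu_2\ge\mu/4$ and $\mu_1+\mu_2\ge11\mu/12$. Hence $\sqrt{\mu_1}+\sqrt{\mu_2}\ge1.3\sqrt\mu$, and
\[
|\partial L_1|+|\partial L_2|\le|\partial L|+2|S|\le9d\sqrt\mu\le7d(\sqrt{\mu_1}+\sqrt{\mu_2}).
\]
So one of $L_1$ and $L_2$ can replace $L$. When $\mu\le m$ for the first time, we have $\mu>m/4=49d^2$, which gives~\eqref{eq:window}.

Now apply Lemma~\ref{lem:dichotomy} to $H_L$ with $g=2r$. If it returns a tree-decomposition, replace $M$ by the smaller set $(M\sm L)\cup\partial L$, and repeat. After at most $n$ rounds, either $|M|\le m$ or we have found a rich wall $W_1$ in $H_L$. In the latter case apply Lemma~\ref{lem:dichotomy} with $g=2r$ to $H_{P\sm(L\cup\partial L)}$.

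If $|M|\le m$, or if this last call returns a tree-decomposition, then $\tw(T)<2m+b$. In this case let $X=\emptyset$. The torso of any $G-\cl(Y)$ is a subgraph of $T$. So by~\eqref{eq:tw}, Lemma~\ref{lem:dichotomy} with $g=2m+b+1$ returns a tree-decomposition of it.

Otherwise we have a second rich wall $W_2$, and the two walls lie in different components of $G-\partial L$. Let $Q$ be a minimal subset of $\partial L$ with this property. Then $Q$ is a minimal separator, and the walls lie in full components $D_1$ and $D_2$. Choose $u\in P\cap D_1$, and let $X=Q\cup\{u\}$. Lemma~\ref{lem:pin} pins $X$ at cost $n^2m^m$. (To apply it, take the empty set for $Y$ and the minimal separator $Q\sm\cl(\emptyset)$ of $G-\cl(\emptyset)$; or simply note that its proof for minimal separators also works with $H=G$. We use the latter form, here and below.)

Let $Y\supseteq X$, and suppose that $G-\cl(Y)$ contains a rich wall $W^*$. It is linked to both $W_1$ and $W_2$, and it lies inside $D_1$ or avoids $D_1$. By Lemma~\ref{lem:equitable}\,(ii), $D_1$ is a union of classes of $\pi(Y)$. If $W^*$ avoids $D_1$, apply Theorem~\ref{thm:walls} with $D=D_1$ and $W=W_1$. Otherwise apply it with $D=V(G)\sm(D_1\cup Q)$ and $W=W_2$. In both cases $W^*$ meets $\cl(Y)$, a contradiction. So Lemma~\ref{lem:dichotomy} with $g=2r$ returns a tree-decomposition. Thus $w=c(2m+b+1)$ works in all cases.
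\end{proof}

\begin{lemma}\label{lem:start}
A fast algorithm finds a tree-decomposition of $G$ with at most $n$ parts, all non-empty and cohesive, whose adhesion sets are minimal separators of size at most $k$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:unbreakable} and then Theorem~\ref{thm:pmc}. Contract all edges of the new tree whose adhesion sets have more than $k$ vertices. A set of more than $k$ vertices lies in at most one part of the first decomposition, so every resulting part $P$ is still contained in one of those parts.

Each row of a rich wall has more than $(k+1)^5$ vertices in $P$. So two such rows that avoid a set $S$ with $|S|<k$ lie in the same component of $G-S$. Finally, the neighbourhood of each component of $G-P$ lies in an adhesion set.
\end{proof}

Root the decomposition of Lemma~\ref{lem:start}. For a node $t$, let $P_t$ be its part, $V_t$ the union of the parts at or below $t$, and $S_t$ the adhesion set towards its parent, with $S_t=\emptyset$ at the root. Let $X_t\se P_t$ be given by Lemma~\ref{lem:seed}.

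A connected set $R$ is \emph{ready at $t$} if there are a component $D$ of $G-S_t$ with $R\se D\se V_t$ and a vertex $z\in D\cap P_t$ such that $N(R)\se\cl(S_t\cup\{z\})$. Note that $V(G)$ is ready at the root.

\begin{construction}\label{con:main}
Let $R$ be ready at $t$, witnessed by $D$ and $z$. We construct a tree-decomposition of $G[R\cup N(R)]$ in which some part contains $N(R)$.

Put $Y=S_t\cup X_t\cup\{z\}$ and $H=G-\cl(Y)$, and form the torso $\widetilde H$ with respect to $P_t$. By Lemma~\ref{lem:seed} and Theorem~\ref{thm:pmc}, we find a tree-decomposition of $\widetilde H$ whose parts $\Omega$ are potential maximal cliques of size at most $w$. If $\widetilde H$ is empty, we take a single empty part. Replace each part $\Omega$ by
\begin{equation}\label{eq:part}
(\cl(Y)\cup\Omega)\cap(R\cup N(R)).
\end{equation}
Each of these sets contains $N(R)$.

Let $R'$ be a component of $G[R\sm(\cl(Y)\cup P_t)]$. Since $N(R)\se\cl(Y)$, it is a component of $H-P_t$. Its neighbours in $H$ form a clique of $\widetilde H$, so one of the sets~\eqref{eq:part} contains $N(R')$. We show below that $R'$ is ready at a node below $t$. Decompose $G[R'\cup N(R')]$ recursively, and join a node of that decomposition whose part contains $N(R')$ to a node whose part~\eqref{eq:part} contains $N(R')$.
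\end{construction}

\begin{theorem}\label{thm:main}
Construction~\ref{con:main} is well-defined. Applied to $V(G)$, it is a fast algorithm that returns a tree-decomposition of $G$ with $n^{O(1)}$ parts, each pinned at cost $2^{\poly(h)}n^7$.
\end{theorem}

\begin{proof}
Let $R'$ be as in the construction, and let $D'$ be the component of $G-P_t$ containing it. Then $D'\se D\se V_t$, so $D'$ meets only parts below $t$. Let $t'$ be the node closest to the root whose part meets $D'$, and choose $z'\in D'\cap P_{t'}$. Then $D'$ is a component of $G-S_{t'}$ contained in $V_{t'}$.

Every neighbour of $R'$ lies in $N(D')\se S_{t'}$ or in $\cl(Y)\cap D'$. The set $Y\se P_t$ avoids $D'$, so Corollary~\ref{cor:local} gives $N(R')\se\cl(S_{t'}\cup\{z'\})$. Thus $R'$ is ready at $t'$, and the construction is well-defined.

The sets treated at any one node are disjoint. So there are at most $n^2$ recursive calls, and each creates at most $n$ parts.

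It remains to pin the sets~\eqref{eq:part}. Every adhesion set of the decomposition in Lemma~\ref{lem:start} is pinned at cost $n^2k^k$ by Lemma~\ref{lem:pin}. Hence $Y$ is pinned at cost $2^{\poly(h)}n^5$.

Consider a non-empty part $\Omega$. Any two of its vertices are joined by a path in $H$ with no inner vertex in $\Omega$, because this holds in $\widetilde H$. If $H-\Omega$ has no full component, then $\Omega$ is a potential maximal clique of $H$. Lemma~\ref{lem:pin} then pins it at an additional factor $n^2w^w$.

Suppose that $H-\Omega$ has a full component. It contains no vertex of $P_t$, since those vertices would form a full component of $\widetilde H-\Omega$. So it lies in a component of $G-P_t$, and $\Omega$ lies in an adhesion set at $t$. This is pinned at an additional factor $n^2k^k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{intro:iso} and~\ref{intro:td}]
For Theorem~\ref{intro:iso} we may assume that both graphs are connected, by comparing their components in pairs. Then apply Theorem~\ref{thm:main} and Lemma~\ref{lem:dp}. For Theorem~\ref{intro:td}, apply Theorem~\ref{thm:main} and Lemma~\ref{lem:list} with $G'=G$.
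\end{proof}

The canonical decompositions of Carmesin and Gollin also have cohesive parts, and so Lemma~\ref{lem:seed} describes them.

\begin{corollary}\label{cor:canonical}
Let $\Tcal$ be a canonical tree-decomposition of $G$ of adhesion less than $k$ that distinguishes all $k$-profiles and has every separable $k$-block as a part \emph{\cite[Theorem~1]{CG}}. Then every part $P$ contains a set $X$ of at most $\poly(h)$ vertices such that $G[P\sm\cl(X)]$ has tree-width at most $\poly(h)$, and the automorphisms of $G$ have at most $2^{\poly(h)}n^2$ restrictions to $\cl(X)$.
\end{corollary}

\begin{proof}
Given a rich wall, orient each separation of order less than $k$ towards the rows that avoid its separator. Any three such separators miss a common row, so this is a $k$-tangle and hence a $k$-profile. Every row meets $P$, so it directs all separations induced by $\Tcal$ towards $P$. Thus $\Tcal$ does not distinguish the tangles of two rich walls. These tangles are therefore equal, which means that the walls are linked. So $P$ is cohesive, and Lemmas~\ref{lem:seed} and~\ref{lem:list} apply.
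\end{proof}

Finally, we show that Theorem~\ref{intro:td} has no canonical version.

\begin{example}\label{ex:canonical}
Obtain $G$ from a cycle of length $j\ge3$ by replacing each vertex by two twins and each edge by a $K_{2,2}$. This graph has path-width at most five, so it has no $K_7$ minor. It is vertex-transitive and has at least $2^j=2^{n/2}$ automorphisms.

In a canonical tree-decomposition of $G$, the nodes with non-empty parts form an invariant subtree. The part at its central node, or the adhesion set at its central edge, is non-empty and invariant under all automorphisms. It is therefore equal to $V(G)$. So some part has at least $2^{n/2}$ distinct restrictions of automorphisms.
\end{example}

\end{document}
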